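\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\uD}{\underline{D}}
\newcommand{\uG}{\underline{G}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
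\DeclareMathOperator{\Frob}{Frob}

\begin{document}
\title{\bf Classification and maximal image of four-dimensional geometric families of Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the four-dimensional geometric compatible families of representations of $G_\Q$ whose Hodge--Tate numbers are not all equal, and we show that their image is as large as possible for almost every prime. Nothing is assumed about the coefficient field, the determinant, self-duality, parity, or the multiplicities of the weights. In particular, Larsen's maximality conjecture holds for every motive of rank four over $\Q$. The main ingredient is a finiteness theorem for three-dimensional conjugate self-dual compatible systems over $\Q(i)$. It also shows that even irreducible two-dimensional mod $\ell$ representations of given conductor and Serre weight exist for only finitely many $\ell$.
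\end{abstract}

\section{Introduction}

This paper concerns the images of four-dimensional compatible families of Galois representations coming from geometry. Dieulefait and Vila \cite{DV} proved that such a family is reducible, or induced, or has generically large image. They assume that the Hodge--Tate numbers are $\{0,1,2,3\}$, that the determinant is $\chi^6$ (with $\chi$ the cyclotomic character), that the traces generate an imaginary quadratic field, and that one Frobenius element is non-degenerate. They also need a ``Condition A'', which forces two-dimensional residual constituents to be odd. We remove these hypotheses.

Results of this kind go back to Serre's work on elliptic curves and abelian surfaces. Larsen \cite{La} proved maximality of the image for a density one set of primes, and conjectured it for almost all primes in the geometric case. Hui and Larsen proved this for monodromy groups of type A \cite{HL1}, and for abelian and hyperk\"ahler varieties \cite{HL2}. In dimension four the remaining difficulty is that $\Sp_4$, $\SO_4$ and $\SL_2\times\SL_2$ have the same maximal torus. The closest earlier work is by Hui \cite{H3}. He treats strictly compatible systems with \emph{distinct} Hodge--Tate numbers, and obtains large residual image in the symplectic case when the similitude character is \emph{odd}. Weiss \cite{We} treats Siegel modular forms, where oddness is known. These results rest on Serre's modularity conjecture, which says nothing about even constituents.

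\medskip\noindent{\bf The Setup.}
Let $E$ be a number field. A \emph{geometric family} is a compatible family of semisimple representations
\[ \rho_\lambda:G_\Q\to\GL_4(E_\lambda), \]
obtained from subquotients of $H^n_{\text{\'et}}(X_{\bar\Q},E_\lambda)$ for a smooth projective $X/\Q$, with Hodge--Tate numbers independent of $\lambda$. We write $\ell$ for the prime below $\lambda$. Geometry is used only through the following properties, where $S$ is a finite set of primes.
\begin{itemize}
\item For $p\notin S\cup\{\ell\}$, $\rho_\lambda$ is unramified at $p$, and the characteristic polynomial of $\Frob_p$ lies in $E[x]$ and is independent of $\lambda$.
\item $\rho_\lambda$ is de Rham at $\ell$, and crystalline if $\ell\notin S$.
\item Over a fixed number field, all inertia groups away from $\ell$ act unipotently \cite[Prop.~6.3.2]{Be}.
\end{itemize}
Irreducibility always means absolute irreducibility, and a bar denotes semisimplified reduction. Let $G_\lambda$ be the Zariski closure of the image of $\rho_\lambda$ over $\bar\Q_\ell$, and let $D_\lambda$ be the derived group of $G_\lambda^\circ$.

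Regard $\rho_\ell=\bigoplus_{\lambda\mid\ell}\rho_\lambda$ as a representation over $\Q_\ell$. It has in the same way a semisimple $\Q_\ell$-group $D_\ell$, with simply connected cover $\tilde D_\ell$. The image is \emph{as large as possible} at $\ell$ if the preimage of $\rho_\ell(G_\Q)$ in $\tilde D_\ell(\Q_\ell)$ is a hyperspecial maximal compact subgroup. For instance, this preimage is $\SL_4(\Z_\ell)$ or $\SU_4(\Z_\ell)$ in the large image case of \cite{DV}.

\begin{theorem}\label{main}
Let $\{\rho_\lambda\}$ be a four-dimensional geometric family whose Hodge--Tate numbers are not all equal. Then the image is as large as possible for almost every $\ell$. Moreover, one of the following holds:
\begin{enumerate}
\item[(i)] $\rho_\lambda$ is reducible for every $\lambda$.
\item[(ii)] There is a number field $F\ne\Q$ such that every $\rho_\lambda$ is irreducible and induced from $G_F$.
\item[(iii)] There is a group $H$ among
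\[ \SL_4,\qquad \Sp_4,\qquad \SO_4,\qquad \Sym^3\SL_2,\qquad \SL_2\otimes 1_2 \]
such that, for almost every $\lambda$, $D_\lambda$ is conjugate to $H$, $\rho_\lambda$ is not induced, and $\bar\rho_\lambda$ is irreducible.
\end{enumerate}
\end{theorem}

For families cut out by algebraic correspondences, no hypothesis remains.

\begin{cor}\label{motive}
Let $M$ be a Grothendieck motive over $\Q$, pure and of rank four over its field of coefficients. Then the Galois image of $M$ is as large as possible for almost every $\ell$.
\end{cor}

The key step is Theorem \ref{finite}, a finiteness theorem for compatible systems over $\Q(i)$ with no bound on their coefficient fields. It has the following consequence.

\begin{cor}\label{even}
Fix an integer $N\geq1$.
\begin{enumerate}
\item[(1)] Fix $k\ge2$. For $\ell$ sufficiently large, every irreducible representation $G_\Q\to\GL_2(\bar\F_\ell)$ of conductor dividing $N$ and Serre weight $k$ is odd.
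\item[(2)] For each prime $p$, there are only finitely many semisimple representations $G_\Q\to\GL_2(\bar\F_p)$, odd or even, of conductor dividing $N$.
\end{enumerate}
In particular, the main theorem of \cite{DV} holds without Condition A.
\end{cor}

Part (2) is the two-dimensional case over $\Q$ of the finiteness conjecture of Khare and Moon \cite{Kh,Mo}. For even representations, Calegari and Venkatesh \cite{CV} derived both parts from a conjectural Serre-type reciprocity law over imaginary quadratic fields.

The starting point is Calegari's observation \cite{Ca} that the adjoint of an even representation is accessible to automorphic methods on unitary groups. We prove finiteness by the ``killing ramification'' induction of Khare and Wintenberger \cite{KW}, propagating finiteness in place of modularity. This change lets us use the vanishing of adjoint Selmer groups \cite{NT,T3}, which needs no residual hypothesis. The induction starts from a discriminant bound in the manner of Tate and Moon \cite{Mo}.

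Our results are not effective. We also do not treat families with equal Hodge--Tate numbers that are not known to come from a motive. The Fontaine--Mazur conjecture predicts that these are twists of Artin representations.

\section{Previous results and tools}

The \emph{formal character} of a reductive subgroup of $\GL_n$ is its maximal torus, viewed as a subtorus of the diagonal torus up to permutation. The \emph{formal bi-character} also records the maximal torus of the derived group inside it. Both can be compared across characteristics. The next theorem is due to Hui, building on work of Serre and Nori: see \cite[Thm.~3.19]{H1} and \cite[\S2 and Thms.~3.1, 3.12]{H2}. Its local hypotheses follow from the three properties above and \cite{FL}.

\begin{theorem}\label{hui}
In any semisimple compatible family, the component group and the formal bi-character of $G_\lambda$ are independent of $\lambda$. For a geometric family there is a Galois number field $L_0$ such that the following hold for large $\ell$.
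\begin{enumerate}
\item[(1)] There is a connected semisimple $\F_\ell$-group $\uD_\ell$, of the same rank as $D_\ell$, acting faithfully and semisimply on $\bar\rho_\ell$. The elements of order $\ell$ in $\bar\rho_\ell(G_\Q)$ generate $\uD_\ell(\F_\ell)^+$, the image of the $\F_\ell$-points of the simply connected cover. This perfect group has the same commutant as $\uD_\ell$.
\item[(2)] The image $\uD_\lambda$ of $\uD_\ell$ on $\bar\rho_\lambda$ is the derived group of a connected reductive group $\uG_\lambda\supset\bar\rho_\lambda(G_{L_0})$, which has the same formal bi-character as $G_\lambda$.
\end{enumerate}
\end{theorem}

We use the terminology of \cite{BLGGT}. Thus ``automorphic'' refers to regular algebraic polarized cuspidal representations, and $r\sim r'$ means that two local lifts lie on a common component. Automorphy of an irreducible polarized representation goes up and down solvable CM extensions over which it stays irreducible. It also passes from $\Ind r$ to $r$ for such extensions \cite[Lemmas 2.2.2, 2.2.4]{BLGGT}.

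Put $k=\bar\F_p$. A finite group $H\subset\GL(V)$ over $k$ is \emph{adequate} \cite[Def.~2.20]{T2} if $H^1(H,k)=H^1(H,\End V/k)=0$ and its semisimple elements span $\End V$. The cohomological conditions hold if
\begin{equation}\label{coh}
H^1(H,k)=H^2(H,k)=H^1(H,\End V)=0 .
\end{equation}

\begin{theorem}\label{alt}
Let $p$ be odd and let $F$ be a CM field with $\zeta_p\notin F$. Let $r_0:G_F\to\GL_n(\bar\Z_p)$ be automorphic, with $\bar r_0(G_{F(\zeta_p)})$ adequate. Let $\Sigma$ be a finite set of places of $F^+$, split in $F$, containing the places above $p$ and those where $r_0$ ramifies. Consider polarized deformations of $\bar r_0$, with fixed multiplier and unramified outside $\Sigma$. In each of the following cases the deformation ring is finite over $\Z_p$, and its $\bar\Z_p$-points are automorphic.
\begin{enumerate}
\item[(a)] $r_0$ is ordinarily automorphic, and the deformations are crystalline and ordinary with fixed regular weights.
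\item[(b)] $r_0$ is crystalline, and at each $v\in\Sigma$ the deformations lie on the unique component through $r_0$ of the local lifting ring (the crystalline one if $v\mid p$).
\end{enumerate}
\end{theorem}

This is \cite[Thms.~7.1, 9.1, 10.1, 10.2]{T1}, restated in \cite[\S\S2.3--2.4]{BLGGT}. The notion of adequacy above, which allows $p\mid n$, may be used by \cite[\S7]{T2}; compare \cite[\S3]{BCG}.

\begin{theorem}[{\cite[Thm.~3.1.2]{BLGGT}}]\label{dwork}
Let $p$ be odd, let $F^+/\Q$ be totally real and Galois, and let $\bar r:G_{F^+}\to\GSp_n(k)$ have multiplier $\bar\chi^{1-n}$. Then $\bar r$ becomes ordinarily automorphic over a totally real extension of $F^+$ which is Galois over $\Q$ and linearly disjoint over $F^+$ from any given finite extension.
\end{theorem}

\begin{theorem}[{\cite[Thm.~5.2]{NT}, \cite[Thm.~A]{T3}}]\label{selmer}
Let $p$ be any prime and $F$ a CM field. If $r:G_F\to\GL_n(\bar\Q_p)$ is automorphic and irreducible on $G_{F(\zeta_{p^\infty})}$, then $H^1_f(F^+,\ad r)=0$.
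\end{theorem}

Automorphic representations satisfy local--global compatibility at every finite place, and their Weil--Deligne representations are pure \cite{Car}. Hence $H^1_f=H^1_g$ in Theorem \ref{selmer}. Finally, three-dimensional automorphic Galois representations are irreducible at every prime \cite[Thm.~2.2.1]{BR}.

\section{Lifting three-dimensional representations}

From now on $K=\Q(i)$, $c$ is a complex conjugation, and $S$ contains $2$. The letter $\iota$ denotes an embedding of $\bar\Q$ in some $\bar\Q_p$.

Call a three-dimensional representation $r$ of $G_K$ \emph{unitary} if $r^c\cong r^\vee$. Let $\cG=\GL_3\rtimes\{1,j\}$, where $jgj^{-1}={}^tg^{-1}$. Suppose $r$ is unitary and irreducible, in characteristic $\neq2$. The matrix $A$ with $r(cgc)=A\,{}^tr(g)^{-1}A^{-1}$ is symmetric, because $3$ is odd. So $c\mapsto Aj$ extends $r$ to a homomorphism $G_\Q\to\cG$, and $c$ fixes a three-dimensional subspace of $\ad r=\mathfrak{gl}_3$. No parity condition is needed for this.

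A \emph{unitary system} is a family $R=(R_\iota)$ of unitary representations $G_K\to\GL_3(\bar\Q_p)$, indexed by all $p$ and $\iota$, such that:
\begin{itemize}
\item every $R_\iota$ is irreducible on every open subgroup;
\item the $R_\iota$ are de Rham, with distinct Hodge--Tate weights independent of $\iota$;
\item at each finite place $v$, their Frobenius-semisimple Weil--Deligne representations all come from a single $\mathrm{WD}_v$ over $\bar\Q$, unramified for almost all $v$;
\item $R$ becomes automorphic over some CM field containing $K$.
\end{itemize}
It has \emph{type $(S,B)$} if $\mathrm{WD}_v$ is unramified outside $S$, wild inertia acts on every $\mathrm{WD}_v$ through a group of order at most $B$, and the weights lie in $[-B,B]$. A mod $p$ representation has \emph{level $(S,B)$} if it is unramified outside $S\cup\{p\}$ and every wild inertia group away from $p$ has image of order at most $B$.

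In the rest of this section $p$ is odd.

\subsection{Local lifts}

Let $w$ be a place of $K$ above $p$. Call a homomorphism $G_{\Q_p}\to\cG(\bar\Z_p)$ \emph{admissible} if its restriction to $G_{K_w}$ is crystalline, has distinct weights, and is potentially diagonalizable.

\begin{lemma}\label{local}
Every $\bar r:G_{\Q_p}\to\cG(k)$ with $\bar r^{-1}(\GL_3)=G_{K_w}$ has an admissible lift whose weights are bounded in terms of $p$.
\end{lemma}

\begin{proof}
We begin with an extension principle. Suppose $\bar r$ lands in a parabolic subgroup $P=MU$, where $M$ has a central cocharacter $\nu$ with positive weights on $\fu=\mathrm{Lie}\,U$. Suppose the $M$-part has a lift $r_M$ over a ring of integers $\cO$, with uniformizer $\varpi$ and residue field $\F$. We claim: \emph{if $h^2(G_{\Q_p},\fu)\le1$, then $\bar r$ has a $P$-valued lift whose $M$-part is an unramified twist of $r_M$.}

Twist $r_M$, through $\nu$, by the unramified character $\Frob\mapsto1+t\in\cO[[t]]^\times$. The $P$-valued lifts with this $M$-part are represented by $\cO[[t,x_1,\dots,x_g]]/(f)$, where $g=\dim Z^1(G_{\Q_p},\fu)$, and $f=0$ if $h^2=0$. There is a point of characteristic zero unless $h^2=1$ and $\varpi\mid f$. In that case the ring modulo $\varpi$ is formally smooth over $\F[[t]]$. So it has an $\F[[t]]$-point, with associated module $\fu_t$, and every cocycle in $\fu$ lifts to $\fu_t$. Hence $H^2(G_{\Q_p},\fu_t)$ has no $t$-torsion. It is non-zero, since it surjects onto $H^2(G_{\Q_p},\fu)$. But it is torsion by local duality, since no Frobenius eigenvalue on $\fu_t$ is constant. This contradiction proves the claim.

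An irreducible mod $p$ representation of $G_{K_w}$ is induced from a character of an unramified extension. Lifting the character gives crystalline lifts, whose weights can be moved by multiples of a number depending only on $p$.

Let $p$ be split. If $\bar r$ has two constituents, then $\fu$ is irreducible of dimension two and $h^2=0$. Suppose it has three, $\eta_1,\eta_2,\eta_3$. Use the claim to lift the two-dimensional subrepresentation, and then the whole. This works unless $\eta_1/\eta_3=\eta_2/\eta_3=\bar\chi$. In that case $\eta_1/\eta_2=1\ne\bar\chi$, and we start with the two-dimensional quotient.

Let $p$ be inert. The conjugate pairing gives an involution $W\mapsto W^\perp$ on $G_{K_w}$-stable subspaces. Suppose first that $W\cap W^\perp=0$ for all $W$. Then $\bar r$ is an orthogonal sum of irreducible representations. Write one of them as $\Ind\eta$, with $\eta$ a character of $\Q_{p^{2d}}^\times$. Conjugate self-duality gives $\eta^{-1}=\eta^{\Frob^a}$ with $a$ odd, and irreducibility gives $d\mid a$. So $d$ is odd and $\eta$ is conjugate self-dual for $\Q_{p^{2d}}/\Q_{p^d}$. It has the same sign as its induction, hence is trivial on $\Q_{p^d}^\times$. It therefore lifts to the crystalline characters
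\begin{equation}\label{char}
x\mapsto\prod_\tau\tau(x/\bar x)^{b_\tau},
\end{equation}
where $\tau$ runs over the $d$ embeddings above a fixed embedding of $K_w$, and each $b_\tau$ may be moved by multiples of $p^d+1$. Induction gives a $\cG$-valued lift.

Otherwise some $W\cap W^\perp$ is a line, and $\bar r$ normalizes a Borel subgroup, with diagonal characters $\eta_1$, $\eta_2$, $\eta_3=(\eta_1^c)^{-1}$. Lift $\eta_1$ freely and $\eta_2$ by (\ref{char}), and take $\nu(t)=\mathrm{diag}(t,1,t^{-1})$. The module $\fu$ is an extension of $\Ind(\eta_1/\eta_2)$ by a character restricting to $\eta_1/\eta_3$. If $\eta_1/\eta_2=\bar\chi$, then $\eta_1/\eta_3=\bar\chi^2\neq\bar\chi$. So $h^2\le1$ and the claim applies.

In all cases choose bounded distinct weights, with those of each subobject exceeding those of the quotient by at least $2$ ($\chi$ has weight $1$). Then $H^1_f=H^1$ for each extension, so the lift is crystalline. It is triangular over an unramified extension, hence potentially diagonalizable \cite[Lemma 1.4.3]{BLGGT}.
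\end{proof}

\subsection{Large images}

Fix a sufficiently large constant $q_0$. Call a finite subgroup of $\GL(V)=\GL_3(k)$ \emph{large} if it has a normal subgroup $\Gamma$ conjugate to $\Omega_3(q)$, $\SU_3(q)$ or $\SL_3(q)$, with $q\geq q_0$ a power of $p$. The quotient by $\Gamma$ is then abelian of order prime to $p$. For fixed $p$, a finite irreducible subgroup which is not large has an abelian normal subgroup of bounded index \cite{Bl}.

Let $\mathbf H$ be $\SO_3$ in the first case and $\SL_3$ in the others. We take $q_0$ so large that the following hold.
\begin{enumerate}
\item[(L1)] $\Gamma$ satisfies (\ref{coh}). Indeed, it is perfect with Schur multiplier prime to $p$. It is adequate by the appendix to \cite{T1} if $p\geq11$, by \cite[Thm.~1.3]{GHT1} if $p=5,7$, and by \cite[Thm.~1.7]{GHT2} if $p=3$.
\item[(L2)] A polynomial of degree at most $100$ in the matrix entries that vanishes on $\Gamma$ vanishes on $\mathbf H$. Indeed, $|\Gamma|\gg q^{\dim\mathbf H}$, while a hypersurface of bounded degree contains $O(q^{\dim\mathbf H-1})$ of its points.
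\end{enumerate}
We apply (L2) to the product of a linear form and a discriminant. For example, an element $g$ normalizing $\Gamma$ lies in $\Gm\mathbf H$, so a generic element of $g\mathbf H$ has distinct eigenvalues. Hence the semisimple elements of $g\Gamma$ span the same space as $g\Gamma$, namely $\End V$.

\subsection{Global lifts}

\begin{theorem}\label{lift}
Let $p\notin S$ and fix $\iota:\bar\Q\to\bar\Q_p$. Let $\bar r:G_\Q\to\cG(k)$ extend a unitary representation of level $(S,B)$ with large image. Suppose that $\bar r|_{G_{\Q_p}}$ has an admissible lift $r_p$ with weights in $[-B,B]$. Then there is a unitary system $R$ of type $(S,B)$ with $\bar R_\iota\cong\bar r|_{G_K}$.
\end{theorem}

The proof adapts \cite[\S\S3--4]{BLGGT}. We give it because we must allow $p=3,5,7$ and places that do not split in $K$.

\begin{proof}
Auxiliary fields are always chosen linearly disjoint from the field cut out by $\bar\chi$ and by the residual representations already introduced. Solvable extensions with this property can have any prescribed completions at finitely many places \cite[\S A.2]{BLGGT}. The coefficient ring $\cO$ is taken sufficiently large.

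\emph{Step 1: a lower bound.} Let $C_p$ be the component through $r_p$ of the ring of crystalline $\cG$-valued lifts. It has dimension $1+9+3$ \cite{Ki}, \cite[\S3.3]{BG}. Consider the ring of lifts of $\bar r$ that are unramified outside $S\cup\{p\}$ and lie on $C_p$.

Since $\bar r$ is irreducible on $G_{K(\zeta_p)}$ and $\zeta_p\notin K$, we have $H^0(\Q,\ad\bar r(1))=0$. So global $H^2$ surjects onto $H^2(\Q_p,\ad\bar r)$. By the Euler characteristic formulas, $\dim Z^1-h^2$ equals $9+6$ globally and $9+9$ at $p$. The usual presentation over $C_p$ (cf.\ \cite[\S4]{BG}) therefore gives dimension at least $13+15-18=10$. As $H^0(\Q,\ad\bar r)=0$, the framing accounts for $9$ variables. Hence the deformation ring has a quotient domain $A$ with $\dim A\geq1$. Let $r_A$ be the corresponding lift.

\emph{Step 2: an ordinary automorphic lift.} Choose a totally real Galois $F^+/\Q$, and put $F=F^+K$, so that the places above $S\cup\{p\}$ split in $F/F^+$, both $\bar r$ and $\bar\chi$ are trivial at them, and $r_p$ is diagonalizable over $F$. For $v$ above $S$, choose a component $C_v$ of the local lifting ring containing the image of $\mathrm{Spec}\,A$. It is flat over $\cO$ by \cite[Thm.~2.5]{Sh}.

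Fix $m>2B$. Let $A_1$ classify the deformations of $\bar r|_{G_{F^+}}$ that lie on the $C_v$, are crystalline and ordinary of weights $\{-m,0,m\}$ above $p$, and are unramified elsewhere. Then $\dim A_1\ge1$ by \cite[Prop.~1.5.1]{BLGGT}.

Take $a>2m$ with $a\equiv-5\pmod{p-1}$. By \cite[Lemma A.2.5]{BLGGT} there is a character $\psi$ of $G_F$ such that $\psi\psi^c=\chi^a$, $\psi$ is unramified at one place in each conjugate pair above $p$, and $\bar\psi/\bar\psi^c$ is ramified at an auxiliary place outside $S\cup\{p\}$. For a point $r$ of $A_1$, the representation
\[ I(r)=\Ind_F^{F^+}(r\otimes\psi) \]
is symplectic with multiplier $\chi^a$. It is crystalline and ordinary, with distinct weights.

We check that the image $H$ of $G_{F^+(\zeta_p)}$ on $I(\bar r)=V_1\oplus V_2$ is adequate. It contains $\Gamma$ as a normal subgroup of index prime to $p$. Its subgroup $H_0$ preserving $V_1$ contains an inertia element at the auxiliary place acting on $V_1$ and $V_2$ by different scalars. So $H$ is irreducible, and the two off-diagonal blocks of $\End(V_1\oplus V_2)$ have no $H_0$-cohomology. Now (L1) gives (\ref{coh}).

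By (L2), each coset of $\Gamma$ in $H_0$ has the same span as its semisimple elements. Consider an element of $H\setminus H_0$ at which $\bar r$ takes the value $gj$. Its square acts on $V_1$ by a multiple of $g\,{}^tg^{-1}$. Taking the standard form for $\SO_3$, we have $g\in\Gm\mathbf H$, and $g\,{}^tg^{-1}$ has distinct eigenvalues for generic such $g$. So (L2) applies to these cosets too. By Burnside's theorem, $H$ is adequate.

By Theorem \ref{dwork}, $I(\bar r)$ is ordinarily automorphic over a totally real field $L^+$, Galois over $\Q$. Apply Theorem \ref{alt}(a) over an auxiliary CM quadratic extension of $L^+$ in which all bad places split. Restriction, tensor product and induction give finite maps of deformation rings \cite[Lemma 1.2.3]{BLGGT}. So $A_1$ is finite over $\cO$, and it has a $\bar\Z_p$-point $r_1$. Moreover $I(r_1)$ is automorphic over $L^+$. Hence $r_1$ is automorphic over $L=L^+K$.

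\emph{Step 3: Harris's tensor product trick.} Pass to a solvable CM extension $L_1$ of $L$ over which $r_1$ is diagonalizable above $p$ \cite[Lemma 1.4.3]{BLGGT}. At one place $u$ in each conjugate pair above $p$, write
\[ r_1\sim\textstyle\bigoplus_i\alpha_{u,i},\qquad r_p\sim\bigoplus_i\beta_{u,i} \]
with crystalline characters. Choose a totally real cubic extension $M^+/L_1^+$, split above $S\cup\{p\}$, whose Galois closure has group $S_3$. (A cyclic extension would destroy adequacy when $p=3$.) Let $M=M^+L_1$, with Galois closure $\tilde M$ over $L_1$.

By \cite[Lemma A.2.5]{BLGGT} there are characters $\theta,\theta'$ of $G_M$, unramified above $S$, with $\theta\theta^c=\theta'\theta'^c=1$ and $\bar\theta=\bar\theta'$, such that:
\begin{itemize}
\item on inertia at the three places above $u$, $\theta$ agrees with the $\alpha_{u,i}$ and $\theta'$ with the $\beta_{u,i}$;
\item $\bar\theta$ ramifies at exactly one of the places above some auxiliary place of $L_1$ that is split over $L_1^+$ and in $\tilde M$.
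\end{itemize}
Put $\tau=\Ind_M^{L_1}\theta$ and $\tau'=\Ind_M^{L_1}\theta'$, with common reduction $W$.

Let $H$ now be the image of $G_{L_1(\zeta_p)}$ in $\GL(V)\times\GL(W)$. It contains $\Gamma\times1$ as a normal subgroup, and the quotient is an extension of $S_3$ by a group $T$ of order prime to $p$. The group $T$ acts on $W$ by three distinct characters. By (L1),
\[ H^i(H,k)=H^i(S_3,k)=0\quad(i=1,2), \]
\[ H^1(H,\End(V\otimes W))=H^1(S_3,(\End W)^T)=H^1(S_2,k)=0 . \]
The elements lying over $1$ or over a transposition act semisimply on $W$, and they span $\End W$. In each of their $\Gamma$-cosets, the elements semisimple on $V$ span $\End V$. So the image of $H$ on $V\otimes W$ is adequate.

Make one more solvable CM extension, so that $\tau$ and $\tau'$ become unramified away from $p$ and residually trivial above $S\cup\{p\}$. The representation $r_1\otimes\tau'$ has distinct weights, since $m>2B$. It is automorphic: use cyclic automorphic induction \cite{AC} from $\tilde M$ to its quadratic subextension, and descend. Above $p$ we have
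\[ r_1\otimes\tau'\sim\textstyle\bigoplus_{i,i'}\alpha_{u,i}\beta_{u,i'}\sim r_p\otimes\tau , \]
so tensoring with $\tau$ sends $C_p$ into the component through $r_1\otimes\tau'$. Above $S$, the product of $C_v$ with the space of unramified lifts of $W$ is irreducible, so tensoring sends it into the component through $r_1\otimes\tau'$.

Thus $r_A\otimes\tau$ is a deformation of the kind in Theorem \ref{alt}(b). As in Step 2, $A$ is finite over $\cO$, so it has a $\bar\Z_p$-point $r$, and $r\otimes\tau$ is automorphic. Undoing the induction and descending the solvable extensions one at a time, we find that $r$ is automorphic over $L$.

\emph{Step 4: the system.} All members of the automorphic family containing $r|_{G_L}$ are irreducible \cite{BR}. The representation $r$ is not potentially abelian, since distinct weights would then make its image solvable. By Theorem \ref{hui}, every member has a non-trivial derived group. This group acts irreducibly, by Clifford's theorem in dimension three.

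Now $r$ is automorphic over every field $L'$ with $K\subset L'\subset L$ and $L/L'$ solvable. The Brauer induction argument of \cite{Di} and \cite[Thm.~5.5.1]{BLGGT} places $r$ in a compatible family $R$ over $K$. The Brauer formula and local--global compatibility show that the semisimplified Weil--Deligne representations are independent of $\iota$ at every place. Purity then determines the monodromy operators. So $R$ is a unitary system. It is unramified above $p$ because $r$ is crystalline. Away from $p$, the image of wild inertia injects into the residual image. Hence $R$ has type $(S,B)$.
\end{proof}

\section{The finiteness theorem}

\begin{theorem}\label{finite}
For every $S$ and $B$ there are only finitely many unitary systems of type $(S,B)$.
\end{theorem}

\subsection{Systems with a given reduction}

\begin{prop}\label{fibre}
Fix any prime $p$, an embedding $\iota:\bar\Q\to\bar\Q_p$, and a semisimple $\bar r:G_K\to\GL_3(\bar\F_p)$. Only finitely many unitary systems of type $(S,B)$ have $\bar R_\iota\cong\bar r$.
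\end{prop}

\begin{proof}
We first show that all these $R_\iota$ become semistable at $w\mid p$ over one finite extension of $K_w$. Consider an irreducible constituent of the Weil group representation in $\mathrm{WD}_w$. Its inertia image is $P\rtimes\langle t\rangle$, with $P$ the wild part and $|P|\le B$. The element $z=t^{B!}$ is central in this group and has order prime to $p$. So Frobenius conjugates $z$ to $z^q$, where $q$ is the norm of $w$. The eigenvalues of $z$ are thus permuted by the $q$-th power map, and $z^{q^6-1}=1$. Hence the inertia image has bounded order. A bounded power of Frobenius is then scalar, so an unramified twist has image of bounded order. Since $K_w$ has finitely many extensions of bounded degree, the assertion follows.

Let $R^\square$ be the Noetherian ring of $\GL_3$-valued lifts of $\bar r$ unramified outside $S\cup\{p\}$. By \cite[Thm.~2.5.5]{Ki}, semistability over the extensions just found, with weights in $[-B,B]$, defines a quotient of $R^\square[1/p]$. Let $A$ be its further quotient by the equations $\tr r(cgc)=\tr r(g^{-1})$. Each $R_\iota$ has a lattice over $\bar\Z_p$ with semisimple reduction, so it defines a closed point $x$ of $\mathrm{Spec}\,A$.

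A tangent vector at $x$ is a cocycle in $\ad R_\iota$ whose class is fixed by $c$ and is de Rham above $p$. Let $L$ be a CM field over which $R$ is automorphic. The class restricts to an element of $H^1_g(L^+,\ad R_\iota)$, which is zero by Theorem \ref{selmer}. Restriction is injective, so the cocycle is a coboundary. Thus the tangent space has dimension at most $8$.

Conjugating $R_\iota$ gives a map from $\hat A_x$ to the completed local ring of $\PGL_3$ at $1$. It is injective on tangent spaces, hence surjective. Its target is a power series ring in $8$ variables, so it is an isomorphism. Therefore the traces are constant on the irreducible component through $x$, which carries only finitely many $\bar\Q_p$-valued characters. Finally, $A$ has finitely many components, and the character of $R_\iota$ determines $R$.
\end{proof}

\subsection{Representations unramified outside $2$}

\begin{prop}\label{base}
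There are only finitely many semisimple representations $G_K\to\GL_3(\bar\F_2)$ unramified outside $2$.
\end{prop}

\begin{proof}
Let $\Phi=\Q_2(i)$, and let $J$ be the image of $G_\Phi$, with its upper numbering. The field cut out by the representation has root discriminant $2^{1+\delta/2}$, where
\[ \delta=\int_{-1}^\infty\bigl(1-|J^u|^{-1}\bigr)\,du . \]
We show that $\delta\le27/4$. The root discriminant is then at most $2^{35/8}<20.8$. This is below Odlyzko's asymptotic lower bound $4\pi e^\gamma>22.3$ \cite{Od}. So the degree is bounded, and Hermite's theorem concludes.

Recall that a quadratic character of a $2$-adic field of absolute ramification index $e$ has break at most $2e$. Equality holds exactly when it is given by the square root of an element of odd valuation.

Suppose the local representation has at most two constituents. Then wild inertia has elementary abelian image. Over the maximal tame subextension, of ramification index $e'$ over $\Phi$, the breaks are at most $4e'$. So $J^u=1$ for $u>4$, and $\delta\le5$.

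Otherwise the local representation is triangular. Its diagonal characters are unramified, because $\Phi$ has residue field $\F_2$. So the inertia group $I$ acts by matrices
\[ \begin{pmatrix}1&x&z\\0&1&y\\0&0&1\end{pmatrix},\qquad z(gh)=z(g)+z(h)+x(g)y(h). \]
Write $x=\sum a_ix_i$ and $y=\sum b_ix_i$, with linearly independent homomorphisms $x_i:I\to\F_2$. We can arrange that the break $u_i$ of $x_i$ satisfies $u_1\le4$, and $u_i\le3$ for $i>1$.

Since $I$ has cohomological dimension one, there are functions $z_{ij}:I\to\F_2$ with $z_{ij}(gh)=z_{ij}(g)+z_{ij}(h)+x_i(g)x_j(h)$. Then $z-\sum a_ib_jz_{ij}$ is a homomorphism, so it vanishes on $I^u$ for $u>4$. On $\ker x_i$, the function $z_{ij}$ is a quadratic character of a field with $e=4$, so its break is at most $8$. For $u>u_i$ we have $I^u=(\ker x_i)^{2u-u_i}$. The same holds with $j$ in place of $i$. Hence $z_{ij}$ vanishes on $I^u$ for
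\[ u>4+\tfrac12\min(u_i,u_j). \]
Thus $J^u=1$ for $u>6$. For $u>11/2$ only $z_{11}$ can survive, so $|J^u|\le2$. This gives $\delta\le13/2+1/4=27/4$.
\end{proof}

\subsection{Proof of Theorem \ref{finite}}

We use the following remark. \emph{For fixed $p$, there are only finitely many semisimple mod $p$ representations of given dimension and level whose image has an abelian normal subgroup of bounded index.} Indeed, by Hermite's theorem there are finitely many possibilities for the fixed field of that subgroup. Over this field the representation is a sum of characters, tame above $p$ and of bounded conductor elsewhere. Class field theory concludes.

We argue by induction on $S$, for all $B$ at once. For $S=\{2\}$, combine Propositions \ref{base} and \ref{fibre} with $p=2$. Assume the theorem for $S$, and let $p\notin S$. We claim:
\begin{quote}
$(*)$ There are only finitely many semisimple unitary mod $p$ representations $\bar r$ of level $(S,B)$.
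\end{quote}
If $\bar r$ has large image, then by Lemma \ref{local} and Theorem \ref{lift} it is the reduction of a system of type $(S,B')$, with $B'$ depending only on $B$ and $p$. So there are finitely many such $\bar r$. The remark covers the other irreducible $\bar r$, and the sums of three characters.

There remains the case where $\bar r$ has an irreducible constituent $\bar\sigma$ of dimension two. Then $\bar\sigma^c\cong\bar\sigma^\vee$, so $\ad^0\bar\sigma$ is unitary of level $(S,B)$. If it has large image, it belongs to a finite set, and the projective image of $\bar\sigma$ is bounded. If not, that projective image is dihedral or bounded, by Dickson's theorem. In both cases the remark applies to $\bar r$. This proves $(*)$.

The mod $p$ reduction of a system of type $(S\cup\{p\},B)$ has level $(S,B)$. So $(*)$ and Proposition \ref{fibre} give the theorem for $S\cup\{p\}$. \qed

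\subsection{Varying the characteristic}

The next proposition takes the place of Serre's conjecture in the pigeonhole argument of \cite{DV}.

\begin{prop}\label{pigeon}
For infinitely many $\ell$, let $\iota_\ell:\bar\Q\to\bar\Q_\ell$ be an embedding, and let $s_\ell:G_\Q\to\SO_3(\bar\F_\ell)$ have level $(S,B)$ and image containing a conjugate of $\Omega_3(\ell)$. Suppose that $s_\ell|_{G_{\Q_\ell}}$ has a crystalline $\SO_3$-valued lift of weights $\{-h,0,h\}$ with $1\le h\le B$. Then there is a unitary system $R$, all of whose members have Zariski closure $\SO_3$, such that for infinitely many $\ell$
\[ \bar R_{\iota_\ell}\cong s_\ell|_{G_K}\qquad\text{and}\qquad s_\ell(c)\neq1 . \]
\end{prop}

\begin{proof}
Use the inclusion $\SO_3\times\{1,j\}\subset\cG$. For large $\ell$, the image of $s_\ell|_{G_K}$ is large by Dickson's theorem, and the local lift is admissible by \cite[Lemma 1.4.3]{BLGGT}. By Theorems \ref{lift} and \ref{finite}, a single system $R$ lifts infinitely many of the $s_\ell|_{G_K}$.

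At each Frobenius element $g$, the equalities $\det R(g)=1$ and $\tr R(g)=\tr R(g^{-1})$ hold modulo infinitely many primes. So they hold exactly. Thus every $R_\iota$ lands in $\SO_3$, and it is dense there by irreducibility on open subgroups. Since $R_\iota^c\cong R_\iota$, it extends uniquely to $\tilde R_\iota:G_\Q\to\SO_3$. For the same reason of uniqueness, $\tilde R_{\iota_\ell}$ lifts $s_\ell$. By quadratic descent, $\tilde R_\iota$ is automorphic over a totally real field. Taylor's theorem \cite{Ta} on irreducible automorphic representations of odd dimension gives $\tr\tilde R_\iota(c)=\pm1$. Hence $s_\ell(c)\ne1$.
\end{proof}

\section{Proof of the Main Theorem}

Extend each $\lambda$ to an embedding $\bar\Q\to\bar\Q_\ell$. The $\bar\rho_\lambda$ have a common level $(S,B)$. By Theorem \ref{hui}, all the $D_\lambda$ and almost all the $\uD_\lambda$ have the same formal character. The semisimple subgroups of $\GL_4$ acting semisimply, sorted by formal character, are as follows.
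\begin{enumerate}
\item The trivial group.
\item $\SL_2$ acting as $2+1+1$, or $\SO_3$ acting as $3+1$.
\item $\SL_3$ acting as $3+1$.
\item $\SL_2\otimes1_2$.
\item $\Sym^3\SL_2$.
\item $\SL_4$.
\item $\SL_2\times\SL_2$, $\SO_4$ or $\Sp_4$, with weights $\pm a,\pm b$.
\end{enumerate}
We first prove the classification. In alternative (iii), residual irreducibility for groups of type A is \cite[Thm.~1.2]{H2}. For $\Sp_4$ it will follow from $\uD_\lambda=\Sp_4$.

\subsection{The first six formal characters}

In 2 and 3, the invariants of $D_\lambda$ form a proper non-zero subrepresentation, so (i) holds. In 5 and 6, (iii) holds.

In 1, write each constituent of $\rho_\lambda$ as induced from a primitive representation. The latter has finite projective image. By Tate's lifting theorem, the constituent is $\Ind_F^\Q(\varphi\otimes\alpha)$, with $\alpha$ of finite image and $\varphi$ a de Rham character. Since $\varphi$ comes from an algebraic Hecke character, this description transfers to every $\lambda$. So either (i) holds, or every $\rho_\lambda$ is irreducible. In the latter case $F\ne\Q$, as the weights are not all equal, and (ii) holds.

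In 4, $\rho_\lambda$ is projectively $\sigma_\lambda\otimes\tau_\lambda$, where $D_\lambda$ acts trivially on the second factor. Suppose one $\rho_\lambda$ is reducible. Then $\ad^0\tau_\lambda=1\oplus\varphi\oplus\varphi^{-1}$, with $\varphi$ de Rham and hence part of a compatible family. For every $\lambda$, the polynomial
\[ (x-1)^4(x-\varphi(g))^2(x-\varphi(g)^{-1})^2 \]
then divides the characteristic polynomial of $\ad\rho_\lambda(g)$, for all $g$ in the Zariski closure of the joint image. Multiplying $g$ by $D_\lambda$ makes $\sigma_\lambda(g)$ arbitrary and does not change $\varphi(g)$ or $\tau_\lambda(g)$. So $\ad^0\tau_\lambda=1\oplus\varphi\oplus\varphi^{-1}$ for every $\lambda$, and (i) holds. Now suppose all $\rho_\lambda$ are irreducible. Then $\rho_\lambda$ is induced exactly when it is isomorphic to its twist by a non-trivial quadratic character. This depends only on the traces, so (ii) or (iii) holds.

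\subsection{The seventh formal character}

The roots of $\SL_2\times\SL_2$ are $\pm2a,\pm2b$, and those of $\SO_4$ are $\pm a\pm b$.

\begin{lemma}\label{root}
Let $R$ be a unitary system with Zariski closures $\SO_3$, and let $L\supset K$ be a number field. Suppose that for infinitely many $\lambda$ and all $g\in G_L$, the eigenvalues $\alpha_i$ of $\bar\rho_\lambda(g)$ can be ordered so that $\bar R_\lambda(g)$ has eigenvalues $\alpha_1/\alpha_2,\,1,\,\alpha_2/\alpha_1$ and
\[ \alpha_1\alpha_2=\alpha_3\alpha_4\qquad(\text{respectively }\ \alpha_1\alpha_4=\alpha_2\alpha_3). \]
Then $D_\lambda=\SL_2\times\SL_2$ (respectively $\SO_4$) for every $\lambda$.
\end{lemma}

\begin{proof}
At a Frobenius element the relations hold modulo infinitely many primes, so they hold exactly for some ordering. Fix any $\lambda$. By Chebotarev's theorem they hold on the identity component $G'$ of the Zariski closure of the image of $\rho_\lambda\oplus R_\lambda$. A maximal torus of $G'$ is irreducible, so on it they hold for one ordering $e_1,\dots,e_4$ of the weights of $\rho_\lambda$. This torus therefore acts faithfully on $\rho_\lambda$, and $G'\to G_\lambda^\circ$ is an isogeny.

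Since $G'$ surjects onto $\SO_3$, the weight $e_1-e_2$ is a root of a factor of type $A_1$ of $D_\lambda$. So $D_\lambda\neq\Sp_4$. On the torus of $D_\lambda$ we have $\sum e_i=0$. The first relation gives $e_2=-e_1$, so the root is $\pm2a$ or $\pm2b$. The second gives $e_4=-e_1$, so the root is $\pm a\pm b$.
\end{proof}

Let $\Sigma_\lambda$ be the image of $\uD_\ell(\F_\ell)^+$ on $\bar\rho_\lambda$. It is perfect and generated by elements of order $\ell$. So for large $\ell$ it lies in the reduction of $\rho_\lambda(G_\Q)\cap D_\lambda$. If $\uD_\lambda$ is $\Sp_4$ or $\SO_4$, then $\Sigma_\lambda$ is irreducible, and hence so is $D_\lambda$. The invariant form of $D_\lambda$ then reduces to the unique invariant form of $\Sigma_\lambda$. Therefore, for large $\ell$:
\begin{equation}\label{match}
\text{if $\uD_\lambda$ is $\Sp_4$ or $\SO_4$, then $D_\lambda$ is the same group.}
\end{equation}

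\subsection{Case (a): $\uD_\lambda=\SL_2\times\SL_2$ infinitely often}

We show that $D_\lambda=\SL_2\times\SL_2$ for every $\lambda$. For $\lambda$ as in the heading, $G_\Q$ permutes the two planes stable under $\uD_\lambda$, and $G_{L_0}$ preserves each.

Suppose the planes are exchanged for infinitely many $\lambda$. Then for one quadratic field $F\subset L_0$, the traces at primes inert in $F$ vanish modulo infinitely many $\lambda$, and so they vanish. Every $\rho_\lambda$ is then reducible on $G_F$, which gives the assertion.

Otherwise $\bar\rho_\lambda=\bar\sigma_1\oplus\bar\sigma_2$ for infinitely many $\lambda$. By Dickson's theorem, the projective image of each $\bar\sigma_i$ contains a conjugate of $\PSL_2(\F_\ell)$. Assume, for a contradiction, that some $D_{\lambda'}$ is irreducible. Then $G^\circ_{\lambda'}\subset\Gm D_{\lambda'}$. Comparing formal bi-characters gives $\uG_\lambda\subset\Gm\uD_\lambda$. Hence
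\begin{equation}\label{det}
\det\bar\sigma_1=\det\bar\sigma_2\quad\text{on }G_{L_0}.
\end{equation}
For large $\ell$ the $\bar\sigma_i$ are Fontaine--Laffaille, and their weights partition the Hodge--Tate numbers \cite{FL}. If these weights were $\{h_1,h_1\}$ and $\{h_2,h_2\}$, then $h_1\neq h_2$, and $\det\bar\sigma_1/\det\bar\sigma_2$ would equal $\bar\chi^{2(h_1-h_2)}$ on inertia at $\ell$. This contradicts (\ref{det}) for large $\ell$.

So we may assume that $\bar\sigma_1$ has distinct weights. Locally at $\ell$ it has a crystalline lift with the same weights \cite[\S2.4.1]{CHT}. Proposition \ref{pigeon} now applies to $\ad^0\bar\sigma_1$. By (\ref{det}) and Lemma \ref{root}, $D_{\lambda'}=\SL_2\times\SL_2$, a contradiction. This proves the assertion. By (\ref{match}), also $\uD_\lambda=\SL_2\times\SL_2$ for almost every $\lambda$.

If (i) fails, some $\rho_\lambda$ is irreducible, hence induced from a quadratic field $F$. Let $\eta$ be the character of $F$. Then $\rho_\lambda\cong\rho_\lambda\otimes\eta$ for every $\lambda$. A decomposition $\rho_\lambda=\sigma_1\oplus\sigma_2$ would force $\sigma_1\cong\sigma_1\otimes\eta$, because $\sigma_1$ and $\sigma_2$ differ on $D_\lambda$. This is impossible, as $D_\lambda$ is irreducible on $\sigma_1$. So (ii) holds.

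\subsection{Case (b): $\uD_\lambda$ is irreducible for almost every $\lambda$}

By (\ref{match}), $D_\lambda$ and $\uD_\lambda$ are the same group for almost every $\lambda$. To obtain (iii), it suffices to show that if $D_\lambda=\SO_4$ infinitely often, then $D_\lambda=\SO_4$ always.

Suppose first that $G_\lambda\not\subset\Gm\SO_4$ for one $\lambda$ with $D_\lambda=\SO_4$. This defines a quadratic field $F$. On $G_\Q\setminus G_F$ the eigenvalues are proportional to $1,-1,t,t^{-1}$, so two of them have sum zero. The trace does not vanish identically there, because a coset of $\SO_4$ spans the matrix algebra. Both properties transfer to every $\lambda'$. So the normalizer of $D_{\lambda'}$ contains a coset $gD_{\lambda'}$ with $\tr g\neq0$, all of whose elements have two opposite eigenvalues. If $D_{\lambda'}=\Sp_4$, the coset contains a scalar. If $D_{\lambda'}=\SL_2\times\SL_2$, then $g$ preserves both planes, and a generic element of the coset has no opposite eigenvalues. Hence $D_{\lambda'}=\SO_4$.

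Otherwise $\rho_\lambda$ is projectively $\sigma_1\otimes\sigma_2$ for infinitely many $\lambda$. The $\ad^0\sigma_i$ are summands of $\ad\rho_\lambda$, so they are crystalline with bounded weights. One of them, say $\ad^0\sigma_1$, has non-zero weights. Since $\Sigma_\lambda$ is irreducible, Dickson's theorem shows that the projective image of $\bar\sigma_1$ contains a conjugate of $\PSL_2(\F_\ell)$. Proposition \ref{pigeon} and the second case of Lemma \ref{root} give $D_\lambda=\SO_4$ for every $\lambda$.

\subsection{The image is as large as possible}

The deduction follows the pattern of \cite{La,HL2}. We may assume that $D_\ell$ is non-trivial. We have shown that there is one type among $A_1,A_2,A_3,C_2$ to which all simple factors of $D_\lambda$ and of $\uD_\lambda$ belong, for almost every $\lambda$. The same is then true of $D_\ell$ and $\uD_\ell$. These groups have the same rank, so they have the same dimension $d$.

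Let $\Delta\subset\tilde D_\ell(\Q_\ell)$ be the preimage of the Galois image. It is compact, so it lies in a parahoric subgroup $\mathcal P(\Z_\ell)$. Let $\underline P$ be the reductive quotient of the special fibre, and let $\bar\Delta$ be the image of $\Delta$ in $\underline P(\F_\ell)$.

Commutators in the identity component of the monodromy group lift to $\tilde D_\ell(\Q_\ell)$. Hence the image of $\Delta$ on $\bar\rho_\ell$ contains $\uD_\ell(\F_\ell)^+$. Modulo its centre, this group is a product of non-abelian simple groups, of order $\gg\ell^d$. The kernel of $\Delta\to\bar\Delta$ is pro-$\ell$. Therefore
\[ \ell^d\ll|\bar\Delta|\le|\underline P(\F_\ell)|\le(\ell+1)^{\dim\underline P}, \]
with a constant independent of $\ell$. For large $\ell$ this forces $\dim\underline P=d$. So $\mathcal P$ is hyperspecial, and $\bar\Delta$ has bounded index in $\mathcal P(\F_\ell)$. That group is generated by unipotent elements, so it has no proper subgroup of index less than $\ell$. Thus $\bar\Delta=\mathcal P(\F_\ell)$. For $\ell\ge5$, a closed subgroup of $\mathcal P(\Z_\ell)$ surjecting onto $\mathcal P(\F_\ell)$ is the whole group \cite[Thm.~1.3]{Va}. So $\Delta=\mathcal P(\Z_\ell)$, and Theorem \ref{main} is proved. \qed

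\section{Proof of the Corollaries}

\subsection{Proof of \ref{motive}}

The realizations of $M$ form a geometric family. At a good prime $p$, the crystalline Frobenius has the same characteristic polynomial as $\Frob_p$ \cite{KM}. By Theorem \ref{main} we may assume, after a Tate twist, that all Hodge--Tate numbers are $0$. The determinant then has finite order, so the weight is $0$.

The eigenvalues of $\Frob_p$ are units away from $p$. They are units above $p$ by weak admissibility, and all their complex absolute values are $1$. So they are roots of unity of bounded degree. The trace of $\rho_\lambda$ thus takes finitely many values, and its image is finite. Hence $D_\ell$ is trivial, and there is nothing to prove. \qed

\subsection{Proof of \ref{even}}

(1) Suppose that even irreducible representations $\bar\sigma$ of weight $k$ and conductor dividing $N$ exist for infinitely many $\ell$. For large $\ell$ they are Fontaine--Laffaille of weights $\{0,k-1\}$. The projective image of inertia at $\ell$ has order at least $(\ell-1)/(k-1)$, which excludes $A_4$, $S_4$ and $A_5$. By Proposition \ref{pigeon} applied to $\ad^0\bar\sigma$, the projective image contains $\PSL_2(\F_\ell)$ only finitely often.

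So $\bar\sigma=\Ind_F^\Q\varphi$ infinitely often, with $F$ quadratic. The field $F$ is real because $\bar\sigma(c)$ is scalar. It is unramified at $\ell$ because the projective inertia image is cyclic of order greater than $2$. So we may fix $F$. On $(\cO_F/\ell)^\times$ the character $\varphi$ is $x\mapsto\tau(x)^{\pm(k-1)}$, for one homomorphism $\tau:\cO_F\to\bar\F_\ell$. Fix a totally positive unit $u\ne1$ with $u\equiv1\pmod N$. By class field theory, $\ell$ divides the norm of $u^{k-1}-1\neq0$. This bounds $\ell$, a contradiction.

(2) For $p=2$ every representation is odd, and the assertion follows from \cite{KW} and class field theory. For odd $p$, the representation $\ad^0\bar\sigma|_{G_K}$ is unitary of bounded level. By $(*)$ and Dickson's theorem, the image of $\bar\sigma$ has an abelian normal subgroup of bounded index. The remark preceding $(*)$ concludes.

Finally, Condition A is used in \cite[\S3.1]{DV} only to show that the two-dimensional residual constituents are odd. These have bounded conductor and, up to twist, Serre weights $4$ and $2$. So (1) replaces it. \qed

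\end{document}
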